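\documentclass[12pt,leqno,twoside]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}

\newcommand{\bC}{{\mathbb C}}
\newcommand{\bP}{{\mathbb P}}
\newcommand{\bQ}{{\mathbb Q}}
\newcommand{\bR}{{\mathbb R}}
\newcommand{\bZ}{{\mathbb Z}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\Pf}{\mathop{\mathrm{Pf}}\nolimits}
\newcommand{\Sing}{\mathop{\mathrm{Sing}}\nolimits}
\newcommand{\m}{\setminus}

\begin{document}

\title[Multiplicity and bi-Lipschitz equivalence]
{On the bi-Lipschitz invariance of the multiplicity of complex hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the multiplicity of a complex hypersurface singularity is not an invariant of its outer Lipschitz geometry. For every $k$ we construct $k$ normal homogeneous hypersurfaces of pairwise different degrees which are bi-Lipschitz homeomorphic.
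\end{abstract}

\maketitle

\section{Introduction}\label{s:intro}

Let $f\in\bC\{x_1,\ldots,x_N\}$ be a reduced function germ with $f(0)=0$, and let $X:=\{f=0\}$. The \emph{multiplicity} of $X$ at the origin is the order of $f$. We give $X$ its \emph{outer metric}, the restriction of the Euclidean distance. Two germs are \emph{bi-Lipschitz equivalent} if there are a homeomorphism $\varphi:(X,0)\to(X',0)$ and a constant $c\ge1$ such that
\[
c^{-1}|x-y|\le|\varphi(x)-\varphi(y)|\le c\,|x-y|\qquad (x,y\in X).
\]

In 1971 Zariski \cite{Za} asked whether the embedded topology of $X$ determines its multiplicity, and several metric versions of his question have been studied since. Comte \cite{Co} proved that the multiplicity is preserved when $c$ is close enough to $1$. Fernandes and Sampaio \cite{FS} reduced the problem to homogeneous sets and treated surfaces in $\bC^3$. With Fern\'andez de Bobadilla \cite{BFS} they proved the bi-Lipschitz invariance of the multiplicity for all complex surfaces, and related the problem to the invariance of the degree at infinity.

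The invariance had been conjectured for all complex analytic sets. Birbrair, Fernandes, Sampaio and Verbitsky \cite{BFSV} disproved this with cones over different embeddings of $\bP^1\times\bP^1$; see also \cite{FJS} and the survey \cite{FS2}. Those examples have higher codimension. To our knowledge, the case of hypersurfaces has remained open:

\begin{question}\label{q:main}
Do two bi-Lipschitz equivalent germs of complex hypersurfaces in $\bC^N$ have the same multiplicity?
\end{question}

The answer is negative:

\begin{theorem}\label{t:main}
For every $k\ge2$ there exist $N$ and irreducible homogeneous polynomials $f_1,\ldots,f_k\in\bC[x_1,\ldots,x_N]$ of pairwise different degrees, such that the hypersurfaces $\{f_i=0\}\subset\bC^N$ are normal and any two of them are related by a bi-Lipschitz homeomorphism which fixes the origin.

One may take $N\le c_0k$, where $c_0$ is an absolute constant.
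\end{theorem}

Products with $\bC$ give examples in all larger dimensions. The homeomorphisms are global, so the degree of an affine hypersurface is not a bi-Lipschitz invariant at infinity either. The singular loci of our cones have dimension $5$, and we do not claim that the homeomorphisms extend to $\bC^N$. The versions of Question \ref{q:main} for isolated singularities and for ambient equivalence are therefore not decided here.

As in \cite{BFSV}, we use the fact that the link of a cone forgets part of the geometry of its projective base. For a hypersurface $V\subset\bP^n$ the difficulty is that the middle Betti number of the link grows with the degree. We compensate for this growth by means of the singular locus $W\subset V$. Its contribution to $\chi(V)$ involves intersection numbers which the link of $W$ does not record.

In our examples $W$ is a smooth fourfold, along which $V$ has transversal type $E_8$. Then $V$ is a topological manifold; see \cite{BD} for other singular hypersurfaces of this kind. We prove that the Euler characteristics $\chi(V)$ and $\chi(W)$ determine the Lipschitz type of the cone up to a bounded ambiguity (Section \ref{s:links}). The equations are sums of Pfaffians, which have enough discrete parameters to make both Euler characteristics agree in many different degrees (Section \ref{s:degrees}). This combination of a finiteness statement with coincidences of power sums follows the way in which Libgober and Wood \cite{LW} found diffeomorphic complete intersections.

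\section{Pfaffian sums and their singularities}\label{s:pfaff}

\subsection{The hypersurfaces}\label{ss:def}
Fix $r\ge2$ and set
\[
n:=6r+7,\qquad N:=n+1,\qquad q:=n-1 .
\]
Let $d$ be a positive multiple of $30$. For each $j=1,\ldots,r$ choose a sequence $a^{(j)}=(a_1,\ldots,a_{2s})$ of non-negative integers with sum $d$, at most one of which is zero. Its length $2s\ge10$ may depend on $j$. Let $A_j$ be a skew-symmetric matrix of size $2s$ whose entry $(i,l)$, for $i<l$, is a general form of degree $a_i+a_l$ on $\bC^N$. Let $g_2,g_3,g_5$ be general forms of degrees $d/2$, $d/3$, $d/5$. Then
\begin{equation}\label{eq:f}
f:=\Pf A_1+\cdots+\Pf A_r+g_2^2+g_3^3+g_5^5
\end{equation}
is homogeneous of degree $d$. We call $f$ a \emph{Pfaffian sum of length $r$}. Let $X\subset\bC^N$ and $V\subset\bP^n$ be its zero sets, and let $W:=\Sing V$. We denote by $K\subset L\subset S^{2N-1}$ the links of the cones over $W\subset V$.

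Write $f=\Phi\circ G$. Here $G=(A_1,\ldots,A_r,g_2,g_3,g_5)$ maps $\bC^N$ to the product $U$ of $r$ spaces of skew-symmetric matrices with $\bC^3$. The critical locus of $\Phi$ is the closure of
\[
\Sigma:=\Sigma_1\times\cdots\times\Sigma_r\times\{0\},
\]
where $\Sigma_j$ is the manifold of matrices of corank $4$. It has codimension $6$, and its normal bundle is $\Lambda^2\cK_j^*$, where $\cK_j$ denotes the kernel bundle. Near a point of $\Sigma_j$ the Pfaffian is a unit times the Pfaffian of a $4\times4$ Schur complement, so its Hessian is nondegenerate in the normal directions.

The matrices of corank at least $6$ have codimension $15$. Hence $\overline\Sigma\m\Sigma$ has codimension $6r+12>N$ in $U$. Since the forms are general, the restriction of $G$ to $\bC^N\m\{0\}$ avoids $\overline\Sigma\m\Sigma$, and it is transversal to $\Sigma$ and to the smooth part of $\{\Phi=0\}$. It follows that $W$ is smooth of dimension $4$, and that near a point of $W$ the hypersurface $V$ is the product of $\bC^4$ with the $E_8$ singularity
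\[
Z:=\{(y,u,w)\in\bC^{6r+1}\times\bC^2 \mid y_1^2+\cdots+y_{6r+1}^2+u^3+w^5=0\}.
\]
In particular $f$ is irreducible, and $X$ is normal of multiplicity $d$. The link of $Z$ is homeomorphic to a sphere \cite{Br}. Therefore $V$ and $L$ are oriented topological manifolds, of real dimensions $2q$ and $2q+1$. The manifold $K$ is smooth of dimension $9$.

\subsection{A neighbourhood of the singular locus}
The orthogonal group $O(6r+1)$ acts on $Z$. Thus a Euclidean vector bundle $\nu$ of rank $6r+1$ over $K$ defines a bundle $Z(\nu)\subset(\nu\otimes\bC)\oplus\bC^2$ with fibre $Z$.

\begin{lemma}\label{l:tube}
There are such a bundle $\nu$ and a diffeomorphism from a neighbourhood of $K$ in $S^{2N-1}$ onto a neighbourhood of the zero section of $(\nu\otimes\bC)\oplus\bC^2$, under which $L$ corresponds to $Z(\nu)$.
\end{lemma}

\begin{proof}
For $x\in K$, let $F_x\subset\bC^N$ be the Hermitian normal space at $x$ to the cone over $W$. The map $(x,v)\mapsto(x+v)/|x+v|$, for small $v\in F_x$, parametrizes a tubular neighbourhood of $K$. In it, $L$ is given by $f(x+v)=0$. This equation is holomorphic in $v$, and all the changes of coordinates below depend smoothly on $x\in K$.

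Let $F'_x\subset F_x$ be the common kernel of $dg_3$ and $dg_5$. As coordinates on $F_x$ we take the orthogonal projection $y\in F'_x$ of $v$, together with $u=g_3(x+v)$ and $w=g_5(x+v)$. By transversality, the function $f-g_3^3-g_5^5$ vanishes with its differential along a graph $y=\eta(u,w)$, and its quadratic part $Q_x$ on $F'_x$ is nondegenerate.

Replace $y$ by $y-\eta(u,w)$. Taylor's formula writes this function as $Q_x(Ty,y)$, where $T=T(x,y,u,w)$ is $Q_x$-self-adjoint and close to the identity. After replacing $y$ by $T^{1/2}y$ we have $f=Q_x(y,y)+u^3+w^5$. The complex orthogonal group retracts onto the real one, so $(F',Q)$ is the complexification of a Euclidean bundle $\nu$.
\end{proof}

\subsection{Homology of the links}
We use the following form of the local Lefschetz theorem \cite[Part II, \S1.3]{GM}. Let $\cX\subset\bC^m$ be a smooth connected locally closed algebraic subvariety, and let $H\subset\bC^m$ be a linear subspace. Let $S$ be a small enough sphere centred at $0$, and let $H_\delta$ be a thin enough neighbourhood of $H$. Then
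\begin{equation}\label{eq:lef}
\pi_i(\cX\cap S,\ \cX\cap S\cap H_\delta)=0\qquad\mbox{for } i<\dim\cX-\operatorname{codim}H .
\end{equation}

\begin{lemma}\label{l:homology}
\begin{enumerate}
\item[(a)] The manifold $K$ is $3$-connected, and its Pontryagin class $p_1(K):H_4(K)\to\bZ$ has image $4\bZ$. Moreover $p_1(K)=-2p_1(\nu)$.
\item[(b)] The manifold $L$ is $(q-1)$-connected. The groups $H_q(L)$ and $H_4(K)$ are free, of ranks $\chi(V)-q-1$ and $\chi(W)-5$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a). Let $\cX$ be the image of $\bC^N\times\Sigma$ in $\bC^N\times U$ under the embedding $(x,A)\mapsto(x,G(x)-A)$, and let $H=\bC^N\times\{0\}$. Then $\dim\cX-\operatorname{codim}H=5$. The degrees of the forms define an action of $\bC^*$ with positive weights which preserves $\cX$, and $0\notin\cX$. Therefore $\cX\cap S$ is homotopy equivalent to $\cX$, hence to $\Sigma$.

Outside the origin, $H$ meets $\overline\cX$ only at points of $\cX$, and transversally. So $\cX\cap S\cap H_\delta$ is a tubular neighbourhood of a copy of $K$. By \eqref{eq:lef}, the map $G:K\to\Sigma$ is $4$-connected.

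The orbit $\Sigma_j$ has the homotopy type of $U(2s)/(Sp(s-2)\times U(4))$. The factor $U(4)$ induces an isomorphism onto $\pi_1(U(2s))$, and each of the two factors induces an isomorphism onto $\pi_3(U(2s))$. Thus $\Sigma_j$ is $3$-connected, and $\pi_4(\Sigma_j)\to\pi_3(U(4))$ is an isomorphism. The latter means that $c_2(\cK_j):H_4(\Sigma_j)\to\bZ$ is an isomorphism.

Consequently $K$ is $3$-connected and $\sum_jc_2(\cK_j):H_4(K)\to\bZ$ is onto. The normal bundle of $K$ in the sphere is $\bigoplus_j\Lambda^2\cK_j^*\oplus\bC^3$, and $c_2(\Lambda^2\cK_j^*)=2c_2(\cK_j)$ on $K$. Hence $p_1(K)=4\sum_jc_2(\cK_j)$. By Lemma \ref{l:tube} this normal bundle is also stably isomorphic to $\nu\oplus\nu$, which gives the last assertion.

(b). The connectivity of $L$ holds for any hypersurface in $\bC^{q+2}$, by \cite[Theorem 5.2]{Mi}. Thus $V=L/S^1$ has the homology of $\bP^\infty$ in degrees less than $q$. As $q$ is even, Poincar\'e duality gives $H^{q+1}(V)=0$ and $H^{q+2}(V)\cong\bZ$, and $H^q(V)$ is free of rank $\chi(V)-q$. The Gysin sequence identifies $H_q(L)\cong H^{q+1}(L)$ with the kernel of the nonzero map $H^q(V)\to H^{q+2}(V)$ given by the hyperplane class. The same argument applies to $K\to W$.
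\end{proof}

\subsection{Euler characteristics}\label{ss:euler}
We write $\sigma_k:=\sum_ia_i^k$ for the power sums of a sequence $a$, and $\sigma_k^{(j)}$ for those of $a^{(j)}$. So $\sigma_1^{(j)}=d$. We give $\sigma_k$ the weight $k$, and set
\begin{equation}\label{eq:delta}
\Delta_j:=\tfrac1{45}\Big(d^6-5d^3\sigma_3^{(j)}+9d\,\sigma_5^{(j)}-5\big(\sigma_3^{(j)}\big)^2\Big),\qquad \Pi_j:=\prod_{l\ne j}\Delta_l .
\end{equation}

\begin{proposition}\label{p:euler}
The numbers $\Theta:=\chi(V)+8\chi(W)$ and $\chi(W)$ are given by polynomials in $d$ and the $\sigma_k^{(j)}$, $k=3,5,7,9$. These polynomials have weighted degree at most $n$, and rational coefficients depending only on $r$. With $\lambda:=3r+\frac{91}{30}$, they have the form
\begin{align}
\Theta&=\Theta_0+\tfrac8{105}\,d^5(N-\lambda d)\sum_j\sigma_7^{(j)}\Pi_j,\label{eq:theta}\\
\chi(W)&=\chi_0+\tfrac1{90}\,d^4\sum_j\sigma_9^{(j)}\Pi_j,\label{eq:chi}
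\end{align}
where $\Theta_0$ involves no $\sigma_7^{(j)}$ or $\sigma_9^{(j)}$, and $\chi_0$ involves no $\sigma_9^{(j)}$.
\end{proposition}

\begin{proof}
Let $D$ be a general hypersurface of degree $d$. Its Euler characteristic is a polynomial of degree $n$ in $d$. The Milnor fibre of $V$ at a point of $W$ is a bouquet of $8$ spheres of even dimension. The formula of Parusi\'nski and Pragacz \cite{PP} therefore reads $\chi(V)=\chi(D)-8\chi(W\m D)$, that is,
\[
\Theta=\chi(D)+8\chi(W\cap D).
\]

\smallskip
\noindent\emph{Intersection numbers on $W$.}
We recall a computation of Pragacz \cite{Pr}. Regard $A_j$ as an alternating form on $\bigoplus_i\cO(-a_i)$. On the Grassmann bundle of $4$-planes, with tautological bundles $\mathcal S$ and $\mathcal Q$, the condition $\mathcal S\subset\ker A_j$ is the vanishing of a section of an extension of $\Lambda^2\mathcal S^*$ by $\mathcal S^*\otimes\mathcal Q^*$. In the fibre product of the $r$ Grassmann bundles, these sections and $g_2,g_3,g_5$ cut out a copy of $W$ transversally. Let $h$ be the hyperplane class. For symmetric polynomials $\phi_j$ in the Chern roots of $\cK_j^*$, of degrees adding up to $4-e$, we get
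\[
\int_Wh^e\prod_j\phi_j=\frac{d^3}{30}\prod_j\langle\phi_j\rangle\big(a^{(j)}\big),
\]
where
\[
\langle\phi\rangle(a):=\sum_{|I|=4}\phi(a_I)\prod_{i<l\in I}(a_i+a_l)\prod_{i\in I,\ l\notin I}\frac{a_i+a_l}{a_i-a_l}.
\]
For a Schur polynomial $s_\alpha$ and an even number of variables, this is the Schur $P$-function:
\[
\langle s_\alpha\rangle=P_{\alpha+(3,2,1,0)} .
\]
It is a polynomial of weight $|\alpha|+6$ in the odd power sums, independent of the number of variables. In particular $\langle1\rangle=P_{321}=s_{321}$ is the polynomial $\Delta$ of \eqref{eq:delta}.

We need the terms which contain the highest power sums. By \cite[III.8]{Ma} one has $P_\beta=2^{-\ell(\beta)}Q_\beta$, where $Q_\beta$ is the Pfaffian of the functions
\[
Q_{(b,c)}=q_bq_c+2\sum_{i=1}^c(-1)^iq_{b+i}q_{c-i},\qquad \sum_kq_kz^k=\exp\Big(2\sum_{k\ \mathrm{odd}}\frac{\sigma_k}kz^k\Big).
\]
Thus $Q_{(b,c,1)}=q_1Q_{(b,c)}-q_cQ_{(b,1)}+q_bQ_{(c,1)}$. For $b>c\ge2$ with $b+c$ odd, the only term of $P_{(b,c,1)}$ containing $\sigma_{b+c}$ is therefore
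\[
(-1)^c\,\sigma_1\sigma_{b+c}/(b+c).
\]
The same expansion shows that $P_{532}$ and $P_{4321}$ do not contain $\sigma_9$. Denoting by $\psi_k$ the power sums of the Chern roots of $\cK^*$, we obtain:

\medskip
\begin{center}
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{|c|l|c|}
\hline
$\phi$ & Schur expansion & $\langle\phi\rangle$, up to lower power sums\\
\hline
$\psi_2$ & $s_2-s_{11}$ & $\frac27\,\sigma_1\sigma_7$\\
$\psi_2^2$ & $s_4-s_{31}+2s_{22}-s_{211}+s_{1111}$ & $\frac49\,\sigma_1\sigma_9$\\
$\psi_4$ & $s_4-s_{31}+s_{211}-s_{1111}$ & $\frac29\,\sigma_1\sigma_9$\\
$\psi_1\psi_3$ & $s_4-s_{22}+s_{1111}$ & $0\cdot\sigma_1\sigma_9$\\
\hline
\end{tabular}
\end{center}

\medskip
\noindent\emph{Chern classes.}
The quotient of $\bigoplus_i\cO(-a_i)$ by $\cK_j$ is symplectic on $W$, so $\psi_1=dh$. The first four power sums of the Chern roots of $\Lambda^2\cK_j^*$ are then
\[
3dh,\qquad 2\psi_2+d^2h^2,\qquad 3dh\,\psi_2,\qquad 3\psi_2^2-4\psi_4+4\psi_1\psi_3 .
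\]
The normal bundle of $W$ is the sum of these $r$ bundles and of $\cO(d/2)$, $\cO(d/3)$, $\cO(d/5)$. For a virtual bundle with power sums $\tau_k$ we have
\[
c_3=\frac{\tau_1^3}6-\frac{\tau_1\tau_2}2+\frac{\tau_3}3,\qquad
c_4=\frac{\tau_1^4}{24}-\frac{\tau_1^2\tau_2}4+\frac{\tau_2^2}8+\frac{\tau_1\tau_3}3-\frac{\tau_4}4 .
\]
For $T_W-\cO(d)$ one has $\tau_1=(N-3rd-\frac{61}{30}d)h$, and the first formula gives
\[
c_3(T_W-\cO(d))=\rho(d)h^3+(N-\lambda d)\,h\sum_j\psi_2^{(j)},
\]
where $\rho$ is a polynomial of degree at most $3$. Multiplying by $dh$ and integrating over $W$ yields $\chi(W\cap D)$. The first row of the table now gives \eqref{eq:theta}.

The class $c_4(T_W)$ is the sum over $j$ of the classes $\frac54\psi_2^2-\psi_4+\psi_1\psi_3$ of $\cK_j^*$, plus a combination of $h^4$, $h^2\psi_2^{(j)}$ and $\psi_2^{(j)}\psi_2^{(l)}$ with $j\ne l$. The integrals of the latter do not involve $\sigma_9$. Since $\frac54\cdot\frac49-\frac29=\frac13$, we get \eqref{eq:chi}. In both computations all terms have weight at most $3+6r+4=n$.
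\end{proof}

\section{Links with given Euler characteristics}\label{s:links}

\begin{theorem}[Finiteness]\label{t:finite}
There is an absolute constant $C$ with the following property. In any finite family of Pfaffian sums with the same $r$, the same $\chi(V)$ and the same $\chi(W)$, the cones $X$ fall into at most $C$ classes under bi-Lipschitz homeomorphisms fixing the origin.
\end{theorem}

It is essential that $C$ does not depend on $r$. We begin with a splitting lemma. It is a weak form of Wall's classification \cite{Wa}, and we prove it directly.

Let $e\ge4$ be even. By a \emph{block} we mean the plumbing, at one point, of a $D^{e+1}$-bundle over $S^e$ with a $D^e$-bundle over $S^{e+1}$. Its boundary is a homotopy sphere. A block is \emph{trivial} if both bundles are. Let $\Gamma$ be the kernel of $\pi_e(SO(e))\to\pi_e(SO)$. Then
\[
|\Gamma|\le4 .
\]
Indeed, the kernel of the map to $\pi_e(SO(e+1))$ is a quotient of $\pi_{e+1}(S^e)=\bZ/2$. The kernel of $\pi_e(SO(e+1))\to\pi_e(SO)$ is generated by the tangent bundle of the odd-dimensional sphere $S^{e+1}$, which has order at most $2$.

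\begin{lemma}\label{l:blocks}
Let $M$ be a compact oriented smooth $(e-1)$-connected manifold of dimension $2e+1$, possibly with boundary. Assume that $H_e(M)$ and $H_{e+1}(M)$ are free of rank $b$ and dual under the intersection pairing. Assume also that
\begin{enumerate}
\item[(i)] $M$ is stably parallelizable, or
\item[(ii)] $e=4$ and $p_1(M):H_4(M)\to\bZ$ has image $4\bZ$.
\end{enumerate}
Then the interior of $M$ contains a boundary connected sum $P$ of $b$ blocks, such that $P\subset M$ induces isomorphisms on $H_e$ and $H_{e+1}$. In each case, for given $e$ and $b$, one may choose $P$ from a list of at most $C_1$ oriented manifolds, where $C_1$ is an absolute constant.
\end{lemma}

\begin{proof}
By the Hurewicz theorem all classes in $H_e(M)$ and $H_{e+1}(M)$ are spherical. They are represented by embedded spheres. For $H_e$ this is general position. For $H_{e+1}$ it is Haefliger's theorem \cite{Ha}, which applies since $M$ is $2$-connected and $2(2e+1)\ge3(e+2)$.

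Let $x\in H_e(M)$ and $y\in H_{e+1}(M)$ satisfy $x\cdot y=1$. By the Whitney trick we can move the sphere representing $x$ until it meets the sphere representing $y$ transversally in one point. A neighbourhood of their union is a block. By the van Kampen and Mayer--Vietoris theorems, its complement is again $(e-1)$-connected, and the groups $H_e$ and $H_{e+1}$ of the complement are $y^\perp$ and $x^\perp$. By induction, any dual bases $(x_i)$, $(y_i)$ are represented by disjoint blocks.

The normal bundle of an $e$-sphere is in the stable range. It is trivial in case (i), and it is determined by $p_1$ in case (ii). In the latter case we choose the basis with $p_1(x_1)=4$ and $p_1(x_i)=0$ for $i>1$. In both cases the normal bundle $\theta_i$ of the sphere representing $y_i$ belongs to $\Gamma$; in case (ii) this is because $\pi_4(SO)=0$.

Suppose that $b\ge5$. Since $|\Gamma|\le4$, there is a nonempty set $I\subset\{2,3,4,5\}$ with $\sum_{i\in I}\theta_i=0$. Joining the corresponding disjoint spheres by tubes, we represent $y=\sum_{i\in I}y_i$ by a sphere with trivial normal bundle. Together with $x=x_i$ for some $i\in I$, it gives a trivial block. The complement of this block satisfies the hypotheses with rank $b-1$; in case (ii) note that $x_1\in y^\perp$.

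Repeating this step, we find $b$ disjoint blocks of which at most four are nontrivial. For each of these four, the number of possible oriented types is bounded independently of $e$. We join the blocks by tubes to obtain $P$.
\end{proof}

\subsection{Proof of Theorem \ref{t:finite}}
By Lemma \ref{l:homology}, the ranks $b$ of $H_q(L)$ and $\beta$ of $H_4(K)$ are the same throughout the family.

\smallskip
\noindent\emph{The singular locus.}
Apply Lemma \ref{l:blocks}(ii) to $K$. The complement of the resulting submanifold is contractible with simply connected boundary, so it is a disc \cite{Sm}. Changing the gluing of this disc amounts to a connected sum with one of the $8$ homotopy $9$-spheres \cite{KM}. Hence $K$ has at most $8C_1$ diffeomorphism types.

Up to homotopy, $K$ has cells only in dimensions $0,4,5,9$, with a single $9$-cell. The bundle $\nu$ is in the stable range, and its restriction to the $4$-skeleton is determined by $p_1(\nu)=-p_1(K)/2$. Since $\pi_5(BO)=0$ and $\pi_9(BO)=\bZ/2$, there are at most two bundles $\nu$ for a given $K$.

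We may thus divide the family into at most $16C_1$ parts, in each of which $(K,\nu)$ is fixed. We work in one part. By Lemma \ref{l:tube}, every $L$ contains the same tube $\mathcal T\subset Z(\nu)$ of some small radius around $K$. Let $E:=\partial\mathcal T$ and $M:=\overline{L\m\mathcal T}$. We orient $E$ once and for all, and we orient each $M$ accordingly.

\smallskip
\noindent\emph{The exterior.}
The manifold $M$ is smooth. It is stably parallelizable, because it lies in the regular part of the zero set of $f:S^{2N-1}\to\bC$. The tube is a bundle of topological discs of dimension $2q-8$ over $K$, and $q\ge18$. So $E$ and $M$ are simply connected, and $H_i(M)\cong H_i(L)$ for $i\le q+1$. By Lemma \ref{l:homology} and Poincar\'e duality in $L$, we may apply Lemma \ref{l:blocks}(i) to $M$, with $e=q$. We obtain $P\subset M$, for which there are at most $C_1$ possibilities.

Let $Y:=\overline{M\m P}$. This is a $(q-1)$-connected cobordism from $E$ to the homotopy sphere $\partial P$. Since $L\m P$ is acyclic, we have
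\[
H_i(Y,E)\cong H_i(L\m P,K)\cong\tilde H_{i-1}(K).
\]
A simply connected cobordism of dimension at least $6$, with simply connected ends and free relative homology, has a handle decomposition with one handle for each homology generator \cite{Sm}, \cite[Chapter VIII]{Ko}. Therefore $Y$ is obtained from a collar of $E$ by attaching $\beta$ handles of index $5$, then $\beta$ handles of index $6$, and one handle of index $10$.

We claim that there are at most two possibilities for $Y$, up to diffeomorphisms which are the identity on $E$. Fix one member of the family, and let $Y_0$ be the union of its collar and of its handles of indices $5$ and $6$. For any member $Y$, we extend the identity of $E$ to an embedding $Y_0\subset Y$, one handle at a time, as follows.

By general position, the complement of the part already embedded is still $10$-connected. So the attaching sphere of the next handle bounds an embedded disc in this complement. Its framing extends over the disc, because $\pi_4(SO)=\pi_5(SO)=0$. This embeds the handle.

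For $i=5,6$, the boundary maps identify both $H_i(Y_0,E)$ and $H_i(Y,E)$ with $H_{i-1}(E)$. Hence $H_*(Y,Y_0)$ is $\bZ$ in degree $10$ and zero otherwise. Let $E_0$ be the second boundary component of $Y_0$. The cobordism $\overline{Y\m Y_0}$ then consists of a single $10$-handle attached to $E_0$. This cobordism is $10$-connected, so $E_0$ is $8$-connected and the attaching sphere generates $\pi_9(E_0)\cong\bZ$. Up to isotopy and reflection such a sphere is unique, and it has two framings, since $\pi_9(SO)=\bZ/2$. The claim follows.

\smallskip
\noindent\emph{The homeomorphism.}
We have divided the family into at most $C:=32C_1^2$ classes, in each of which $(K,\nu)$, $Y$ and $P$ are fixed. Let $L$ and $L'$ belong to the same class.

Insert a collar between $Y$ and $P$, and join them by a tube across it. The rest of the collar is contractible with simply connected boundary, so it is a disc. Thus $M$ is the union of the boundary connected sum $Y\natural P$ and of a disc $D^{2q+1}$, and the same holds for $M'$. There is a diffeomorphism between the complements of these discs which is the identity on $E$. We extend it radially over the discs, and by the identity over $\mathcal T$. This gives a homeomorphism $\varphi:L\to L'$.

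Near a point of $K$, the map $\varphi$ is the restriction of a diffeomorphism between open subsets of $S^{2N-1}$, by Lemma \ref{l:tube}. Near any other point, $L$ and $L'$ are smooth submanifolds of the sphere. There $\varphi$ is a piecewise diffeomorphism, except at the centre of the disc. The radial extension of a diffeomorphism of $S^{2q}$ is bi-Lipschitz. So $\varphi$ and $\varphi^{-1}$ are locally Lipschitz for the outer metrics, and hence Lipschitz by compactness.

Finally, $x\mapsto|x|\,\varphi(x/|x|)$ is a bi-Lipschitz homeomorphism $X\to X'$ which fixes the origin. \qed

\section{The choice of the degrees: proof of Theorem \ref{t:main}}\label{s:degrees}

\begin{theorem}\label{t:coincide}
For every $r\ge2$ there exist $r$ Pfaffian sums of length $r$, of pairwise different degrees, with the same $\chi(V)$ and the same $\chi(W)$.
\end{theorem}

We first show that the power sums in Proposition \ref{p:euler} can be prescribed, and then we solve the equations.

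\subsection{Prescribing odd power sums}
In this section the index $k$ runs over $1,3,5,7,9$. Put $\gamma_k:=\sum_{i=1}^5(i/15)^k$, so that $\gamma_1=1$. The next lemma is an easy case of the Hilbert--Kamke problem, since the number of summands is not limited.

\begin{lemma}\label{l:sums}
There are $\delta>0$ and an integer $B>0$ with the following property. Let $v=(v_k)\in(B\bZ)^5$, with $v_1$ large enough and $|v_k/v_1^k-\gamma_k|\le\delta$ for all $k$. Then there is a sequence $a$ as in \S\ref{ss:def} with $\sigma_k(a)=v_k$ for all $k$.
\end{lemma}

\begin{proof}
Let $\mu(a):=(a^k)_k\in\bR^5$. Let $\Lambda^+$ and $\Lambda$ be the semigroup and the group generated by the vectors $\mu(a)$ for positive integers $a$. By Vandermonde's determinant, $\Lambda\supset(B\bZ)^5$ for some $B$. For the same reason, the map $(a_1,\ldots,a_5)\mapsto\sum\mu(a_i)$ is a local diffeomorphism at $(1,\ldots,5)/15$. Choose $\delta$ so that the image of a small neighbourhood of this point contains the cube of radius $3\delta$ around $(\gamma_k)$.

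Call $v\in\Lambda$ \emph{$R$-good} if $|v_k-\gamma_kR^k|\le2\delta R^k$ for all $k$. Let $v$ be $R$-good, and put $R':=R^{9/10}$. If $R$ is large, the vector $(v_k-\gamma_kR'^k)_k$ equals $\sum_{i=1}^5\mu(a_i)$ for positive real numbers $a_i$ comparable to $R$. Round the $a_i$ to integers. The remainder $v-\sum\mu(a_i)$ then has coordinates $\gamma_kR'^k+O(R^{k-1})$. Since $k-1<9k/10$, it is $R'$-good, provided that $R$ exceeds some constant $R_0>1$.

By iteration, every $R$-good vector with $R>R_0$ is the sum of an element of $\Lambda^+$ and of an element of a fixed finite set $\Lambda_0\subset\Lambda$. Choose $w\in\Lambda^+$ such that each element of $w+\Lambda_0$ is a sum of at least ten generators of $\Lambda^+$. If $v$ is as in the statement, then $v-w$ is $v_1$-good. Hence $v$ is a sum of at least ten generators. If their number is odd, we append a zero to the sequence.
\end{proof}

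\subsection{Solving the equations in $\bQ[t]$}
We prove Theorem \ref{t:coincide}. Fix a multiple $d_*>r^2+3$ of $30B$. For $i,j=1,\ldots,r$ we set
\[
d_i(t):=t^2+it+d_*,
\]
and we look for the power sums of the $j$-th sequence of the $i$-th hypersurface in the form
\begin{equation}\label{eq:ansatz}
\begin{array}{lll}
\sigma_1=d_i,\quad &\sigma_3=\gamma_3d_i^3+B,\quad &\sigma_5=\gamma_5d_i^5+jB,\\[3pt]
&\sigma_7=\gamma_7d_i^7+u_{ij},\quad &\sigma_9=\gamma_9d_i^9+v_{ij},
\end{array}
\end{equation}
with $u_{ij},v_{ij}\in t\,\bQ[t]$, $\deg u_{ij}<14$ and $\deg v_{ij}<18$.

With these values of $\sigma_3$ and $\sigma_5$, formula \eqref{eq:delta} defines polynomials $\Delta_j(d)$. They have degree $6$, since their leading coefficient is $s_{321}(\frac1{15},\ldots,\frac5{15})>0$. They are pairwise coprime, since
\[
\Delta_j-\Delta_l=(j-l)Bd/5\qquad\mbox{and}\qquad\Delta_j(0)=-B^2/9\ne0 .
\]

\begin{lemma}\label{l:crt}
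Let $m\in\bQ[d]$ have degree $e\le6$, with all its roots in the real interval $[0,3]$. Let $F_1,\ldots,F_r\in\bQ[t]$ have degree at most $2n$, the same coefficient of $t^{2n}$, and the same constant term. Then there are $w_{ij}\in t\,\bQ[t]$, of degree less than $26-2e$, such that
\[
F_i+m(d_i)\sum_jw_{ij}\,\Pi_j(d_i)
\]
does not depend on $i$.
\end{lemma}

\begin{proof}
For real $t$ we have $d_i(t)>3$, so $m(d_i)$ has no real root. If $t_0$ were a common root of $m(d_i)$ and $m(d_l)$ with $i\ne l$, then $(i-l)t_0=d_i(t_0)-d_l(t_0)$ would be real. Thus the polynomials $t,m(d_1),\ldots,m(d_r)$ are pairwise coprime.

Their product has degree at most $12r+1\le2n$. By the Chinese remainder theorem there is a polynomial $F$ with $F\equiv F_i$ modulo $t\,m(d_i)$ for all $i$. We can choose it of degree at most $2n$, and with the same coefficient of $t^{2n}$ as the $F_i$. The quotient $(F-F_i)/(t\,m(d_i))$ then has degree at most
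\[
2n-2-2e=12r+12-2e .
\]
For fixed $i$, the polynomials $\Delta_j(d_i)\in\bQ[t]$ are pairwise coprime of degree $12$. By partial fractions, the quotient is a combination of the $\Pi_j(d_i)$ with coefficients of degree at most $\max\{11,24-2e\}=24-2e$. Multiplying these coefficients by $t$ gives the $w_{ij}$.
\end{proof}

First let $F_i$ be the value of the polynomial $\Theta$ at \eqref{eq:ansatz} with $u_{ij}=0$. Since $\Theta$ has weighted degree at most $n$, we have $\deg F_i\le2n$, and the coefficient of $t^{2n}$ is determined by the $\gamma_k$. The values \eqref{eq:ansatz} at $t=0$ do not depend on $i$, so neither does $F_i(0)$. We apply Lemma \ref{l:crt} with $m=\frac8{105}d^5(N-\lambda d)$, noting that $0<N/\lambda<3$. By \eqref{eq:theta}, we obtain polynomials $u_{ij}$ of degree less than $14$ for which $\Theta$ does not depend on $i$.

Next let $F_i$ be the value of the polynomial $\chi(W)$ at \eqref{eq:ansatz}, with these $u_{ij}$ and with $v_{ij}=0$. The $u_{ij}$ change neither the leading coefficients in \eqref{eq:ansatz} nor the values at $t=0$. So Lemma \ref{l:crt} applies again, now with $m=d^4/90$. By \eqref{eq:chi}, we obtain polynomials $v_{ij}$ of degree less than $18$ for which $\chi(W)$ does not depend on $i$. This step does not affect $\Theta$.

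The polynomials in \eqref{eq:ansatz} have rational coefficients, and their constant terms lie in $B\bZ$. If $t$ is a sufficiently divisible positive integer, their values therefore lie in $B\bZ$, and the $d_i$ are distinct multiples of $30$. Moreover $\sigma_k/d_i^k\to\gamma_k$ as $t\to\infty$. For large such $t$, Lemma \ref{l:sums} provides sequences with these power sums. By Proposition \ref{p:euler}, the corresponding $r$ Pfaffian sums have the same $\chi(W)$ and the same $\chi(V)=\Theta-8\chi(W)$. This proves Theorem \ref{t:coincide}. \qed

\subsection{Proof of Theorem \ref{t:main}}
Let $k\ge2$ now be the integer in the statement, and let $C$ be the constant of Theorem \ref{t:finite}. Apply Theorem \ref{t:coincide} with $r=Ck$. We get $Ck$ irreducible normal homogeneous hypersurfaces in $\bC^N$, $N=6Ck+8$, of pairwise different degrees. By Theorem \ref{t:finite} they fall into at most $C$ classes under bi-Lipschitz homeomorphisms fixing the origin. One of these classes has at least $k$ members. \qed

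\end{document}
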